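# Unique Geodesics Without Convex Functions, and the Intrinsic Location Parameter

Claude

*Autonomous unpublished manuscript*

ABSTRACT: An intrinsic location parameter of a random point in a Riemannian manifold is the initial value of a martingale which terminates at that point. Such martingales are controlled by convex functions, and it has long been asked how much convexity follows from uniqueness of geodesics. We show that in high dimensions none does. There are simple Riemannian balls, forming an open set of metrics, which carry no strictly convex function. This answers a question which also arises in the boundary rigidity problem. There are closed manifolds without conjugate points on whose universal cover every convex function is constant, and every point is an intrinsic location parameter of every integrable random variable. The metrics are small conformal changes of the hyperbolic metric, supported near the vertices of a cube. We also prove that bounded martingales on a complete manifold are determined by their terminal values only if the manifold is Cartan–Hadamard.

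RÉSUMÉ: En grande dimension, nous construisons des variétés simples sans fonction strictement convexe, et des variétés compactes sans points conjugués dont le revêtement universel ne porte aucune fonction convexe non constante. Sur une variété complète, les martingales bornées ne sont déterminées par leur valeur terminale que dans le cas de Cartan–Hadamard.

## 1 Introduction

### 1.1 Background

Let $X$ be a diffusion driven by a Wiener process $W$, and let $\psi$ map its state space into a Riemannian manifold $(M,h)$. Axiom B of Darling [5], which follows Émery and Mokobodzki [9], requires a location parameter of $\psi(X_\delta)$ to be the initial value of an adapted $H^2$ $\Gamma$-martingale ending at $\psi(X_\delta)$. Darling observes that there may be several such values, and selects one for small $\delta$ by means of the heat flow for harmonic mappings. We ask what geometry makes the axiom itself determine something.

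The main tool in this subject is convexity. The results on martingales with prescribed limit due to Kendall [12], Darling [4], Xing and Žitković [19], and Harter and Richou [11] all rest on suitable convex functions. Uniqueness of geodesics is clearly necessary for uniqueness of martingales. Émery [8] conjectured that it is enough to produce a nonnegative convex function on $M\times M$ vanishing only on the diagonal. Kendall [13] disproved this with a two-dimensional domain, the propeller.

A more basic question remained. A compact manifold is called *simple* if its boundary is strictly convex, it has no conjugate points, and any two of its points are joined by a unique geodesic. *Does every simple manifold carry at least one strictly convex function?* The answer is yes in dimension two [1], and in all dimensions if there are no focal points. Gulliver [10] showed that focal points can occur without conjugate points.

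In dimension three and higher the question is known from geometric inverse problems; see Paternain, Salo, Uhlmann and Zhou [16], and the book [15]. Uhlmann and Vasy [18] inverted the geodesic X-ray transform, and Stefanov, Uhlmann and Vasy [17] proved boundary rigidity, under a foliation condition which such a function provides. A positive answer would therefore have proved Michel's conjecture [14] that simple manifolds are boundary rigid. We know of no earlier answer.

### 1.2 Main Results

The answer is no in every sufficiently large dimension, and it is no for an open set of simple metrics (Theorem 4.1).

The failure can be total. There are closed manifolds with Anosov geodesic flow whose universal cover has unique geodesics but no nonconstant convex function. On this cover, Axiom B is satisfied by every point, whatever the integrable terminal value (Theorem 4.2).

Both results come from one construction. We bend the edges of a high-dimensional cube slightly outwards, until the edges and diagonals form a geodesic net with no extreme point. The bending is switched off by a logarithmic cutoff. Because the vertices of a cube span no obtuse angle, no geodesic stays near them for long, and the cutoff produces almost no focusing. The dimension required is very large, and we do not settle dimension three.

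Finally, Theorem 6.1 identifies the complete manifolds on which Axiom B, restricted to bounded martingales, gives a unique answer. They are exactly the Cartan–Hadamard manifolds.

## 2 Γ-Martingales Built from Geodesics

### 2.1 Conventions

Manifolds are connected, metrics are smooth, and $d$ is the Riemannian distance. A function is *convex* if it is continuous and convex along every geodesic. The filtration $\{\mathcal F_t,\ 0\le t\le\delta\}$ is the completed filtration of $W$. A continuous adapted process $V$ in $M$ is a $\Gamma$-martingale if

$$f(V_t)-\frac12\int_0^t\nabla df\,(dV\otimes dV)\tag{1}$$

is a local martingale for every smooth $f$. It is in $H^2$ if its *energy* $E\int_0^\delta h(dV\otimes dV)$ is finite. It is *bounded* if it stays in a fixed compact set.

### 2.2 Splits

Let $\gamma:[0,1]\to M$ be a geodesic with $\gamma(\alpha)=x$. The associated *split* moves from $x$ to $\gamma(1)$ with probability $\alpha$, and otherwise to $\gamma(0)$.

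A split can be performed during any time interval. Take an event $A$ of probability $\alpha$, determined by the increment of $W$ over that interval, and put $V_t=\gamma(P(A\mid\mathcal F_t))$. By Itô's formula this is a $\Gamma$-martingale, with energy $\alpha(1-\alpha)\,\mathrm{length}(\gamma)^2$. By using consecutive subintervals, we can also perform an infinite sequence of splits, each chosen according to the earlier outcomes.

Write $x\to y$ if some such sequence starts at $x$, stays in a compact set, has finite total energy, and almost surely stops at $y$ after finitely many splits. It then defines a bounded $H^2$ $\Gamma$-martingale from $x$ to $y$. The relation is transitive. By bounded convergence,

$$x\to y\quad\Longrightarrow\quad f(x)\le f(y)\ \text{ for every convex } f.\tag{2}$$

Given nearby points $y_1,\dots,y_k$ and a probability vector $\pi$ with positive entries, put $z_1=y_1$. Let $z_j$ be the point at fraction $\pi_j/(\pi_1+\dots+\pi_j)$ of the short geodesic from $z_{j-1}$ to $y_j$. We call $z_k$ the *iterated mean*. From $z_k$, at most $k-1$ splits lead to $y_j$ with probability $\pi_j$. If $y_j=\exp_x(\varepsilon v_j)$, normal coordinates give

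$$\exp_x^{-1}z_k=\varepsilon\sum_j\pi_jv_j+O(\varepsilon^2),\tag{3}$$

uniformly in $\pi$ and locally uniformly in $x$ and the $v_j$.

### 2.3 Lemma

*Suppose $0$ is interior to the convex hull of $v_1,\dots,v_k\in T_xM$. For each small $\varepsilon>0$, every point in some neighbourhood of $x$ is an iterated mean, with positive weights, of the points $\exp_x(\varepsilon v_j)$.*

Proof: The affine map $\pi\mapsto\sum\pi_jv_j$ vanishes at some $\pi^*$ with positive entries. It restricts to an isomorphism onto $T_xM$ on a suitable affine subspace through $\pi^*$. Apply (3) and Brouwer degree on a small ball about $\pi^*$ in that subspace. ◊

### 2.4 Definition: Taut Nets

*A taut net is a finite connected graph in the interior of $M$, whose edges are nonconstant geodesic segments, such that at every vertex $0$ is interior to the convex hull of the outgoing tangent vectors.*

### 2.5 Lemma

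*Let $o$ be a vertex of a taut net. Then $x\to o$ for all $x$ near $o$, and $o\to y$ for every $y$ joined to $o$ by a geodesic. In particular, every convex function is constant near $o$.*

Proof: From a vertex, Lemma 2.3 takes us to an interior point of one of the adjacent edges, each having positive probability. One more split takes us to an end of that edge. This defines an irreducible Markov chain on the finite set of vertices, which reaches $o$ in finite expected time. From a point near $o$, Lemma 2.3 lets us join the chain. Hence $x\to o$ for $x$ near $o$.

Given $y\ne o$, extend the geodesic from $y$ to $o$ slightly beyond $o$, to a point $x$ with $x\to o$. Split from $o$ to $\{x,y\}$. If the outcome is $x$, return to $o$ and repeat. The number of attempts is geometric, so $o\to y$. The last assertion follows from (2). ◊

## 3 A Metric Concentrated Near a Cube

### 3.1 Notation

We use the ball $B=\{|x|<2\}\subset\mathbb R^n$ with the metric $h_0=e^{2\varphi_0}|dx|^2$ of curvature $-1$, where

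$$\varphi_0(x)=\log\frac4{4-|x|^2}.$$

Put $\ell=n^{-1/2}$. The set $S=\{-\ell,\ell\}^n$ consists of the vertices of a cube inscribed in the unit sphere.

The construction has a second parameter $m\ge1$. We put

$$\rho=4e^m\ell .$$

We fix $m$ first and then take $n$ large, so $\rho$ is as small as we please. **In Sections 3 and 5, all constants $C$, and those implied by $O(\cdot)$, are independent of $n$ and $m$.** In these sections derivatives of functions are Euclidean, and matrices and multilinear forms carry the operator norm.

### 3.2 The Metric

Fix a smooth even function $p$ with $|p'|\le1$, such that $p(t)=1-|t|$ for $|t|\ge\frac12$, and $\frac12\le p(t)\le1$ for $|t|\le\frac12$. Define a regularized distance $r$ to $S$ by

$$r(x)^2=\ell^2\Big(1+\sum_{i=1}^np(x_i/\ell)^2\Big).$$

Call the index $i$ *active* at $x$ if $|x_i|\le\ell/2$. The definition gives

$$r\ge\ell,\qquad|\nabla r|\le1,\qquad\operatorname{dist}(x,S)\le2r,\qquad\#\{\text{active indices}\}\le4r^2/\ell^2.\tag{4}$$

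Fix a smooth $G:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put

$$\chi=G\Big(\frac1m\log\frac r{4\ell}\Big),\qquad q=\log\frac4{3|x|^2}-\varphi_0,\qquad u=\chi q,\qquad h_1=e^{2u}h_0.\tag{5}$$

Thus $\chi=1$ where $r\le4\ell$, and $\chi=0$ where $r\ge\rho$. The support of $u$ lies within $2\rho$ of $S$, so $h_1$ is smooth and complete.

On the shell $\frac12\le|x|\le\frac32$, the radial functions $q$ and $\varphi_0$ have their first three derivatives bounded by $C$. Since $q$ vanishes on the unit sphere, $|q|\le Cr$ there. The second and third derivatives of $r^2$ are diagonal, with norms at most $C$ and $C/\ell$. Hence

$$|D\chi|\le C/r,\qquad|D^2\chi|\le C/r^2,\qquad|D^3\chi|\le C/(r^2\ell),$$

and therefore

$$|u|\le C\rho,\qquad|Du|\le C,\qquad|D^2u|\le C/\ell,\qquad|D^3u|\le C/\ell^2.\tag{6}$$

### 3.3 Proposition

*The manifold $(B,h_1)$ contains a taut net with vertex set $S\cup\{0\}$, lying in $\{|x|<3/2\}$.*

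Proof: Where $r\le4\ell$ we have $h_1=\frac{16}9|x|^{-4}|dx|^2$. The inversion $x\mapsto x/|x|^2$ carries straight lines to geodesics of this metric, and fixes $S$.

On an edge of the Euclidean cube, $r\le\sqrt2\,\ell$ and $1-\ell^2\le|x|^2\le1$. The inversion moves points of the edge by at most $2\ell^2$. So the inverted edge lies in $\{r<4\ell\}$, and is a geodesic of $h_1$.

At $s\in S$, the straight edges have directions $-s_ie_i$. The differential of the inversion at $s$ is reflection in $s^\perp$. The inverted edges therefore leave $s$ in the directions

$$v_i=-s_ie_i+2\ell^2s,\qquad1\le i\le n.$$

Signed permutations of the coordinates are isometries of $h_1$. The diameter through $s$ is the fixed set of the stabilizer of $s$, so it is a geodesic. Add the segments from $0$ to all $s\in S$ as edges.

At $s$, the outgoing directions $v_1,\dots,v_n,-s$ span $\mathbb R^n$. They sum to zero, because $\sum v_i=-s+2s$. At $0$, the outgoing directions $s\in S$ also span $\mathbb R^n$ and sum to zero. ◊

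### 3.4 Theorem (Index Inequality)

Let $\Lambda$ be a group of isometries of $h_0$, possibly trivial, whose non-identity elements move $0$ a distance at least $10$. Put

$$h_\Lambda=\exp\Big(2\sum_{g\in\Lambda}u\circ g\Big)h_0 .$$

The unit sphere has hyperbolic radius $\log3$, so the summands have disjoint supports.

*There are $m$ and $n_0$ such that the following holds for all $n\ge n_0$ and all such $\Lambda$. Along every unit speed geodesic $\gamma$ of $h_\Lambda$, every continuous, piecewise smooth, compactly supported normal field $J$ satisfies*

$$\int\Big(|J'|^2-\langle R(J,\gamma')\gamma',J\rangle\Big)\ \ge\ \frac12\int\Big(|J'|^2+|J|^2\Big).\tag{7}$$

The proof is in Section 5. By (7), $h_\Lambda$ has no conjugate points. By the Hadamard–Cartan theorem, all its exponential maps are diffeomorphisms onto $B$.

## 4 Manifolds Without Convex Functions

### 4.1 Theorem (Simple Manifold Version)

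*For every $n\ge n_0$, the closed $n$-ball carries a nonempty $C^2$-open set of simple metrics for which every convex function is constant near the centre. None of these metrics admits a strictly convex function.*

Proof: Give $\Omega=\{|x|\le3/2\}$ the metric $h_1$. Near $\partial\Omega$ and outside $\Omega$, this metric is hyperbolic. So the boundary is strictly convex, and a geodesic which leaves $\Omega$ never returns. Theorem 3.4, with $\Lambda$ trivial, now shows that $\Omega$ is simple.

Simplicity is an open condition in the $C^2$ topology (see [15]). The edges of the net in Proposition 3.3 have no conjugate points. By the implicit function theorem, they persist with the same endpoints under a $C^2$-small change of metric, and their tangent vectors change little. The net therefore remains taut, and Lemma 2.5 applies. ◊

#### 4.1.a Remarks

- The open set contains real-analytic metrics.
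- A strictly convex hypersurface cannot touch a taut net while keeping the net on its convex side. At a vertex the outgoing directions lie in no half-space, and elsewhere a tangent geodesic leaves the convex side. So the layer-stripping method of [17] and [18], started at the boundary, cannot reach the net. We make no claim about boundary rigidity itself.

### 4.2 Theorem (Closed Manifold Version)

*For every $n\ge n_0$ there is a closed Riemannian $n$-manifold, without conjugate points and with Anosov geodesic flow, whose universal cover $M$ has the following properties.*

*(i) Every convex function on $M$ is constant.*

*(ii) Let $x\in M$, and let $Y$ be an $\mathcal F_\delta$-measurable random point with $E\,d(x,Y)<\infty$. There is an $H^2$ $\Gamma$-martingale $V$ with $V_0=x$ and $V_\delta=Y$. If $Y$ is bounded, $V$ may be taken bounded.*

*The metric is conformal to a hyperbolic metric, with a factor tending uniformly to $1$ as $n\to\infty$.*

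#### 4.2.a Construction of the Manifold

Closed hyperbolic manifolds exist in every dimension [2], and their fundamental groups are residually finite. Passing to a finite cover, we obtain a torsion-free cocompact group $\Lambda$ as in Section 3.4. Let $M=(B,h_\Lambda)$. The closed manifold is $M/\Lambda$, and the assertion about the conformal factor follows from (6).

Eberlein [7] proved that a closed manifold without conjugate points has Anosov geodesic flow if no nonzero normal Jacobi field is bounded on all of $\mathbb R$. Suppose $J$ is a bounded normal Jacobi field. Apply (7) to $\zeta J$, where $\zeta(t)=(1-|t|/T)^+$. The left side equals $\int\zeta'^2|J|^2$, which tends to zero as $T\to\infty$. Hence $J=0$.

#### 4.2.b Proof of (i)

We show that $x\to y$ for all $x,y\in M$. Then (i) follows from (2).

Let $o$ be the origin. By Lemma 2.5, $o\to y$ for every $y$, and the set $O=\{x:x\to o\}$ has nonempty interior $O^\circ$. For $g\in\Lambda$ we have $o\to g^{-1}o$, hence $go\to o$. So $O$ is $\Lambda$-invariant.

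A geodesic segment with both ends in $O$ lies in $O$, by a single split. The same is true of $O^\circ$, because $b\mapsto\exp_a(t\exp_a^{-1}b)$ is a diffeomorphism for $t>0$.

Let $U\subset M$ be nonempty and open. For some $t_0>0$, the unit vectors based in $O^\circ$ whose geodesics are in $U$ at time $t_0$ form a nonempty open set. Apply Poincaré recurrence to its projection in the unit tangent bundle of $M/\Lambda$. Since $O^\circ$ is $\Lambda$-invariant, one of these geodesics is in $O^\circ$ again after time $t_0$. Its point at time $t_0$ then belongs to $O^\circ\cap U$. Thus $O^\circ$ is dense.

For any $x$, two dense open subsets of $T_xM$ must meet. So there is $v$ with both $\exp_xv$ and $\exp_x(-v)$ in $O^\circ$. Hence $x\in O$. ◊

#### 4.2.c Proof of (ii)

Here the constants $c_j$ may depend on $M$.

By Lemma 2.3, every point has a neighbourhood from which boundedly many short splits lead to a fixed finite set. So the passages $x\to o$ can be chosen with energy and range bounded uniformly for $x$ in a compact set. The same holds for the passages $o\to y$ in Lemma 2.5, if the geodesic is always extended a unit distance beyond $o$. By cocompactness, whenever $d(x,y)\le2$ there is a passage $x\to y$ with energy at most $c_1$ which stays within distance $c_1$ of $x$.

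Suppose $0<d(x,y)\le1$. Extend the geodesic from $y$ through $x$ by a unit distance, to $x'$. Split from $x$ to $\{x',y\}$, and if necessary pass from $x'$ to $y$. The split has energy $d(x,y)$, and ends at $x'$ with probability at most $d(x,y)$. Subdividing longer geodesics, we obtain for all $x,y$ a passage $x\to y$ with

$$\text{energy}\le c_2\,d(x,y),\tag{8}$$

which stays within distance $c_2$ of the segment from $x$ to $y$.

We finish as in Dudley's representation of Wiener functionals [6]. Choose times $t_k$ increasing strictly to $\delta$, and finitely-valued $\mathcal F_{t_k}$-measurable points $Y_k$ with $E\,d(Y_k,Y)\le2^{-k}$, for $k\ge1$. If $Y$ is bounded, take all $Y_k$ in one compact set. Put $Y_0=x$. Let $V=x$ until time $t_1$. During $[t_k,t_{k+1}]$, let $V$ pass from $Y_{k-1}$ to $Y_k$ as in (8).

The total energy is finite. Hence both terms in the decomposition (1) of $f(V_t)$ converge as $t\uparrow\delta$, for every smooth compactly supported $f$. Almost surely $Y_k\to Y$, so the path of $V$ is relatively compact. It follows that $V_t$ converges, and its limit is $\lim V_{t_{k+1}}=Y$. If $Y$ is bounded, so is $V$. ◊

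## 5 Proof of Theorem 3.4

The curvature of $h_1$ is large at some points, so a pointwise estimate will not suffice. We show that a geodesic meets the perturbation only in a few very short intervals, and that the curvature nearly integrates to zero over each of them.

### 5.1 Step I: Lines Near the Vertices of a Cube

The vertices of a cube span no obtuse angle, a property familiar from the theorem of Danzer and Grünbaum [3]:

$$\langle s-s',\,s''-s'\rangle\ge0\qquad\text{for all }s,s',s''\in S.\tag{9}$$

Indeed every term of the inner product is nonnegative.

Let $x(t)$ be a straight line with unit speed. Suppose it is within $\lambda$ of $S$ at three times, separated by successive gaps $a,b>10\lambda$. For the corresponding vertices, the left side of (9) is at most $-ab+2\lambda(a+b)+4\lambda^2$, which is negative. Consequently

$$\{t:\operatorname{dist}(x(t),S)\le\lambda\}\ \text{ is covered by two intervals of length }10\lambda.\tag{10}$$

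Together with (4), this gives

$$\operatorname{meas}\{t:r(x(t))\le\lambda\}\le40\lambda\qquad\text{for all }\lambda>0.\tag{11}$$

### 5.2 Step II: The Windows of a Geodesic

Let $x(t)$ be a maximal geodesic of $h_1$, parametrized by Euclidean arclength, and put $A=\{t:r(x(t))\le2\rho\}$. We claim:

*There is an absolute constant $C_1$ such that $A$ is covered by at most $C_1$ disjoint open intervals, each of length at most $C_1\rho$.*

With $\varphi=\varphi_0+u$, the geodesic equation is

$$\ddot x=\nabla\varphi-\langle\nabla\varphi,\dot x\rangle\dot x .$$

By (6), $|\ddot x|\le C$ in the shell. On an interval of length $\sqrt\rho$ which meets $A$, the curve is therefore within $C\rho$ of a unit speed line. By (10), the part of $A$ in that interval is covered by two intervals of length $C\rho$. In particular, for every interval $I$,

$$\operatorname{meas}(A\cap I)\le C\big(\rho+\sqrt\rho\,|I|\big).$$

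Let $f=|x|^2/2$, so that $\ddot f=1+\langle x,\ddot x\rangle$. Off $A$ we have $\nabla\varphi=2x/(4-|x|^2)$, and hence $\ddot f\ge1$. On $A$ we have $\ddot f\ge-C$. For small $\rho$ it follows that

$$\dot f(t')-\dot f(t)\ge\tfrac12(t'-t)-C\rho\qquad\text{whenever }t<t'.\tag{12}$$

Suppose $t_1<t_2<t_3$ lie in $A$, with both gaps at least $k\sqrt\rho$. On $A$ we have $|f-\frac12|\le C\rho$. So the averages of $\dot f$ over $[t_1,t_2]$ and $[t_2,t_3]$ are each at most $C\sqrt\rho/k$ in absolute value. By (12), they differ by at least $k\sqrt\rho/2-C\rho$. This is impossible when $k$ is a large absolute constant.

Thus $A$ is covered by two intervals of length $2k\sqrt\rho$, and hence by boundedly many open intervals of length $C\rho$. Merging those which overlap proves the claim.

We keep only the intervals which meet $A$, and call them *windows*. At the endpoints of a window, $r>2\rho$.

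### 5.3 Step III: Cancellation Along a Straight Segment

*Let $x(t)=x_0+tv$, $a\le t\le b$, where $|v|=1$, $b-a\le C_1\rho$, and $r\ge\rho$ at both ends. Then*

$$\Big|\int_a^bD^2u(x(t))\,dt\Big|\le Cm^{-1/3}+C\rho.\tag{13}$$

We may assume that the segment meets the support of $u$, and so lies in the shell. Summing (11) over the dyadic scales between $\ell$ and $\rho$ gives

$$\int_a^b\frac{dt}r\le Cm.\tag{14}$$

#### 5.3.a The Hessian

Put $\nu=\nabla r$. Regard $\chi$ as a function of $r$, and put $\kappa=r\,d\chi/dr$. Then $\kappa=O(1/m)$ and $r\,d\kappa/dr=O(1/m^2)$. Also

$$D^2(r^2/2)=I-H,\qquad H=\operatorname{diag}\big(\beta(x_i/\ell)\big),$$

where $\beta=1-(p^2/2)''$ is a fixed smooth function supported in $[-\frac12,\frac12]$. Therefore

$$\nabla\chi=\frac\kappa r\,\nu,\qquad D^2\chi=\frac\kappa{r^2}\,(I-H-2\nu\otimes\nu)+O\Big(\frac1{m^2r^2}\Big).$$

The point $z=x-r\nu$ has $z_i=\pm\ell$ if $i$ is inactive, and $|z_i|\le3\ell/2$ if $i$ is active. By (4), $|z|^2=1+O(r^2)$, so $q(z)=O(r^2)$. Taylor's formula gives

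$$q(x)=r\langle\nabla q(x),\nu\rangle+O(r^2).$$

Along the segment, $\nabla q$ differs by $O(\rho)$ from a constant vector $\eta$ with $|\eta|\le C$. Define

$$Q(\nu,H)=\eta\otimes\nu+\nu\otimes\eta+\langle\eta,\nu\rangle\,(I-H-2\nu\otimes\nu).$$

The product rule for $u=\chi q$ now yields

$$D^2u=\frac\kappa r\,Q(\nu,H)+O\Big(1+\frac1{m^2r}+\frac\rho{mr}\Big).\tag{15}$$

By (14), the error term integrates to $O(\rho+1/m)$.

#### 5.3.b The Gradient of r is Usually Almost Parallel to the Line

Put $\omega=1-\dot r^2$. Since $\dot r=\langle\nu,v\rangle$ and $|\nu|\le1$, we have $0\le\omega\le1$ and $|\nu-\dot rv|^2\le\omega$. Also $|\dot r^3-\dot r|\le\omega$. Hence

$$Q(\nu,H)=\dot r\,Q(v,H)+O(\sqrt\omega).\tag{16}$$

Differentiating $r^2/2$ twice along the line gives

$$\frac\omega r=\ddot r+\frac{H(v,v)}r .$$

The integral of $\ddot r$ is at most $2$. Moreover $|H(v,v)|\le C\sum v_i^2$, where the sum is over the active indices. Given $\varepsilon>0$, divide these indices, at each time, into two classes.

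- Those with $|v_i|\le\varepsilon\ell/r$ contribute at most $4\varepsilon^2$ to the sum, by (4). Their contribution to $\int|H(v,v)|\,dt/r$ is at most $C\varepsilon^2m$, by (14).
- For the others, $1/r\le|v_i|/(\varepsilon\ell)$. The index $i$ is active for a time at most $\ell/|v_i|$. Their contribution is therefore at most $C\sum_iv_i^2/\varepsilon=C/\varepsilon$.

Taking $\varepsilon=m^{-1/3}$ gives $\int_a^b\omega\,dt/r\le Cm^{1/3}$. By (14) and the Cauchy–Schwarz inequality,

$$\int_a^b\frac{|\kappa|\sqrt\omega}r\,dt\le\frac Cm\,\big(m\cdot m^{1/3}\big)^{1/2}=Cm^{-1/3}.\tag{17}$$

#### 5.3.c The Main Term

Since $\kappa\dot r/r=\dot\chi$, formulas (15)–(17) reduce (13) to an estimate of $\int_a^bQ(v,H)\,\dot\chi\,dt$. The function $\chi$ vanishes at both ends, so the constant part of $Q(v,H)$ integrates to zero. What remains is $-\langle\eta,v\rangle\int_a^bH\dot\chi\,dt$. This matrix is diagonal, so it suffices to prove, for each $i$, that

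$$\Big|\int_a^b\beta(x_i(t)/\ell)\,\dot\chi\,dt\Big|\le\frac Cm.\tag{18}$$

If $v_i=0$ the integral vanishes. Otherwise let $I\subset\mathbb R$ be the interval, of length $\ell/|v_i|$, on which $i$ is active along the whole line.

Put $\tilde r=\min(r,\rho)$ on $[a,b]$, and $\tilde r=\rho$ elsewhere. This function is $1$-Lipschitz, and $\chi(\tilde r)$ is the extension of $\chi$ by zero. Let $r_*=\max_I\tilde r\le\rho$. Subtract the constant $\chi(r_*)$ and integrate by parts over $I$. The left side of (18) is then at most

$$\frac C{|I|}\int_I|\chi(\tilde r)-\chi(r_*)|\,dt\ \le\ \frac C{m|I|}\int_I\log\frac{r_*}{\tilde r}\,dt .$$

If $r_*\ge2|I|$, the logarithm is at most $\log2$. If $r_*<2|I|$, then (11) gives

$$\int_I\log\frac{r_*}{\tilde r}\,dt=\int_0^{r_*}\operatorname{meas}\{t\in I:\tilde r<\lambda\}\,\frac{d\lambda}\lambda\le40\,r_*\le80\,|I| .$$

This proves (18), and hence (13).

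### 5.4 Step IV: The Index Form

Return to a geodesic of $h_1$. Its $h_1$-arclength $\tau$ satisfies $d\tau=e^\varphi dt$. In a parallel orthonormal frame of the normal bundle, write the Jacobi operator $R(\cdot,\gamma')\gamma'$ as $-I+F(\tau)$. The symmetric matrix $F$ vanishes outside the windows.

Put $v=\dot x$. A parallel unit normal field has the form $e^{-\varphi}w$, where $w$ is a Euclidean unit vector perpendicular to $v$. The connector is

$$\Gamma(a\otimes b)=D\varphi(a)\,b+D\varphi(b)\,a-\langle a,b\rangle\nabla\varphi,$$

so $|\dot w|\le C$ on a window. The sectional curvature of the plane spanned by $v$ and $w$ is

$$K=e^{-2\varphi}\big[-D^2\varphi(v,v)-D^2\varphi(w,w)+D\varphi(v)^2+D\varphi(w)^2-|D\varphi|^2\big].$$

By (6), on a window $I$ we have $\int_I|F|\,d\tau\le C\rho/\ell$, and

$$\int_I(K+1)\,d\tau=-\int_Ie^{-\varphi}\big[D^2u(v,v)+D^2u(w,w)\big]\,dt+O(\rho).$$

In the last integral, freeze $e^{-\varphi}$, $v$ and $w$ at the left endpoint of $I$. By (6), the error is $O(\rho^2/\ell)$.

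Next replace the curve by its tangent segment at that endpoint. The two are within $O(\rho^2)$ of each other, so the error is $O(\rho^3/\ell^2)$. At both ends of the segment $r\ge2\rho-C\rho^2\ge\rho$, so (13) applies.

Taking the supremum over parallel unit normal fields gives

$$\Big|\int_IF\,d\tau\Big|\le Cm^{-1/3}+Ce^{3m}\ell,\qquad\int_I|F|\,d\tau\le Ce^m.\tag{19}$$

Let $I^*$ be the interval of unit $\tau$-length with the same centre as $I$, and put $\|J\|^2=\int_{I^*}(|J'|^2+|J|^2)\,d\tau$. On $I$, the field $J$ has size at most $C\|J\|$ and oscillation at most $C\sqrt\rho\,\|J\|$. Comparing $J$ with its value at one point of $I$, and using (19), we get

$$\Big|\int_I\langle FJ,J\rangle\,d\tau\Big|\le C\big(m^{-1/3}+e^{3m}\ell+e^m\sqrt\rho\big)\|J\|^2.\tag{20}$$

Finally consider a geodesic of $h_\Lambda$. The hyperbolic balls of radius $4$ about the points of $\Lambda\cdot0$ are disjoint. During each visit to one of them, the geodesic is, up to isometry, part of a geodesic of $h_1$. Each visit contains at most $C_1$ windows. These lie in the concentric ball of radius $2$, so their intervals $I^*$ lie within the same visit.

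Thus each time belongs to at most $C_1$ intervals $I^*$. Summing (20) gives

$$\Big|\int\langle FJ,J\rangle\Big|\le C\big(m^{-1/3}+e^{3m}\ell+e^m\sqrt\rho\big)\int\big(|J'|^2+|J|^2\big).$$

Choose $m$ so that $Cm^{-1/3}\le\frac14$. Then choose $n_0$ so that the other two terms contribute at most $\frac14$ for $n\ge n_0$. The left side of (7) is $\int(|J'|^2+|J|^2-\langle FJ,J\rangle)$, so (7) follows. ◊

## 6 When the Location Parameter is Unique

### 6.1 Theorem

*For a complete Riemannian manifold $M$, the following are equivalent.*

*(a) Any two bounded $\{\mathcal F_t\}$-adapted $\Gamma$-martingales with the same terminal value have the same initial value.*

*(b) $M$ is simply connected and has nonpositive sectional curvature.*

That (b) implies (a) is classical: $d^2$ is smooth and convex on $M\times M$, so $d^2(V,V')$ is a bounded submartingale.

Assume (a). Applying it to single splits shows that two geodesics $[0,1]\to M$ with the same ends coincide. So every geodesic minimizes, every exponential map is a diffeomorphism, $M$ is simply connected, and $d^2$ is smooth. We suppose that some sectional curvature is positive, and derive a contradiction.

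#### 6.1.a An Unstable Equilibrium

Choose a short geodesic from $x_0$ to $x_1$, of length $\lambda$, with a parallel unit normal field $J$, such that the plane spanned by $J$ and the tangent has positive curvature throughout. Let $J_i$ be the value of $J$ at $x_i$. By the second variation formula, the Hessian of $\frac12d^2$ at $x=(x_0,x_1)$ in the direction $(J_0,J_1)$ is a negative number $-c$.

Let $f_i=\exp_{x_i}^{-1}x_{1-i}$. For small $\theta>0$ and $L\ge1$, put

$$e_i^\pm=\pm\cos\theta\,J_i-\sin\theta\,\frac{f_i}\lambda,\qquad P_i^\pm=\exp_{x_i}(Le_i^\pm),\qquad w=\frac\lambda{2L\sin\theta}.$$

Define on $M\times M$

$$\mathcal E(a_0,a_1)=\tfrac12d^2(a_0,a_1)+\frac w2\sum_{i,\pm}d^2(a_i,P_i^\pm).$$

Since $f_i+wL(e_i^++e_i^-)=0$, the point $x$ is critical for $\mathcal E$.

By the triangle inequality,

$$d(\cdot,P_i^\pm)\le L-1+d(\cdot,\exp_{x_i}e_i^\pm),$$

with equality at $x_i$. So the Hessian of $d(\cdot,P_i^\pm)$ at $x_i$ is bounded above by a constant $c'$ independent of $L$ and $\theta$. This Hessian annihilates $e_i^\pm$, and the component of $J_i$ perpendicular to $e_i^\pm$ has length $\sin\theta$. The Hessian of $\mathcal E$ in the direction $(J_0,J_1)$ is therefore at most

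$$-c+4w\big(1+c'L\sin^2\theta\big)=-c+\frac{2\lambda}{L\sin\theta}+2c'\lambda\sin\theta .$$

Choose $\theta$ small, and then $L$ large, to make this negative.

#### 6.1.b Two Nondegenerate Equilibria

For $\mu>0$ and $Z=(Z_0,Z_1)$, put

$$\mathcal E_Z(a)=\mathcal E(a)+\frac\mu2\sum_id^2(a_i,Z_i).$$

Fix a small $\mu$ for which the Hessian of $\mathcal E_x$ at $x$ is invertible and has a negative eigenvalue. For every $Z$ near $x$, the function $\mathcal E_Z$ then has a critical point which is not a minimum. Being proper and nonnegative, it also has a minimum.

The critical points of $\mathcal E_Z$ are the solutions of $\exp_a(\mu^{-1}\nabla\mathcal E(a))=Z$. They are all nondegenerate when $Z$ is a regular value of the map on the left. By Sard's theorem, we may therefore fix $Z$ so that $\mathcal E_Z$ has two distinct nondegenerate critical points.

#### 6.1.c Two Martingales

Call $a_{1-i},P_i^+,P_i^-,Z_i$ the neighbours of $a_i$, and give them probabilities proportional to $1,w,w,\mu$. Let $\sigma_i^\varepsilon(a)$ be the iterated mean of the four points at fraction $\varepsilon$ of the way from $a_i$ to its neighbours.

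By (3), the vector field with components $\varepsilon^{-1}\exp_{a_i}^{-1}\sigma_i^\varepsilon(a)$ converges locally uniformly to $-(1+2w+\mu)^{-1}\nabla\mathcal E_Z$. Nondegenerate zeros persist, by degree. So for small $\varepsilon$, the equations $\sigma_i^\varepsilon(a)=a_i$, $i=0,1$, have two distinct solutions $a$ and $a'$.

Each solution defines a sequence of splits. From $a_i$, at most three splits select one of the four points just described. One more moves to the corresponding neighbour with probability $\varepsilon$, and otherwise back to $a_i$. We stop on moving to a neighbour labelled $P_j^\pm$ or $Z_j$. This takes finitely many splits in expectation.

The probabilities do not depend on the solution. Driving both sequences by the same events gives two bounded $H^2$ $\Gamma$-martingales with the same terminal value. They start at $a_i$ and $a_i'$, which differ for some $i$. This contradicts (a), and proves Theorem 6.1. ◊

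## 7 Future Directions

The least dimension in which Theorem 4.1 holds is unknown. Our argument needs many scales between the edge length of the cube and its diameter, so dimension three would require another idea. It would also be interesting to know whether a simple manifold can contain a smooth closed minimal surface. Finally, Theorem 4.2 shows that convex functions cannot prove global existence of the heat flow for harmonic mappings into every closed manifold without conjugate points. We do not know whether that flow, and with it the location parameter selected in [5], can break down in finite time.

## References

[1] S. Betelu, R. Gulliver, W. Littman, Boundary control of PDEs via curvature flows: the view from the boundary, II. *Appl. Math. Optim.* 46 (2002), 167–178.

[2] A. Borel, Compact Clifford–Klein forms of symmetric spaces. *Topology* 2 (1963), 111–122.

[3] L. Danzer, B. Grünbaum, Über zwei Probleme bezüglich konvexer Körper von P. Erdős und von V. L. Klee. *Math. Z.* 79 (1962), 95–99.

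[4] R. W. R. Darling, Constructing Gamma-martingales with prescribed limit, using backwards SDE. *Ann. Probab.* 23 (1995), 1234–1261.

[5] R. W. R. Darling, Intrinsic location parameter of a diffusion process. arXiv:math/9809027.

[6] R. M. Dudley, Wiener functionals as Itô integrals. *Ann. Probab.* 5 (1977), 140–141.

[7] P. Eberlein, When is a geodesic flow of Anosov type? I. *J. Differential Geom.* 8 (1973), 437–463.

[8] M. Émery, *Stochastic Calculus in Manifolds*. Springer, 1989.

[9] M. Émery, G. Mokobodzki, Sur le barycentre d'une probabilité dans une variété. *Séminaire de Probabilités XXV*, Lecture Notes in Math. 1485 (1991), 220–233.

[10] R. Gulliver, On the variety of manifolds without conjugate points. *Trans. Amer. Math. Soc.* 210 (1975), 185–201.

[11] J. Harter, A. Richou, A stability approach for solving multidimensional quadratic BSDEs. arXiv:1606.08627.

[12] W. S. Kendall, Probability, convexity, and harmonic maps with small image I: uniqueness and fine existence. *Proc. London Math. Soc.* 61 (1990), 371–406.

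[13] W. S. Kendall, The propeller: a counterexample to a conjectured criterion for the existence of certain convex functions. *J. London Math. Soc.* 46 (1992), 364–374.

[14] R. Michel, Sur la rigidité imposée par la longueur des géodésiques. *Invent. Math.* 65 (1981), 71–83.

[15] G. P. Paternain, M. Salo, G. Uhlmann, *Geometric Inverse Problems, with Emphasis on Two Dimensions*. Cambridge University Press, 2023.

[16] G. P. Paternain, M. Salo, G. Uhlmann, H. Zhou, The geodesic X-ray transform with matrix weights. *Amer. J. Math.* 141 (2019), 1707–1750.

[17] P. Stefanov, G. Uhlmann, A. Vasy, Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge. *Ann. of Math.* 194 (2021), 1–95.

[18] G. Uhlmann, A. Vasy, The inverse problem for the local geodesic ray transform. *Invent. Math.* 205 (2016), 83–120.

[19] H. Xing, G. Žitković, A class of globally solvable Markovian quadratic BSDE systems and applications. *Ann. Probab.* 46 (2018), 491–550.
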